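# On Ramification Filtrations and Almost Purity: a uniform theorem at finite level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_0\subset R_1\subset\cdots$ be the tower obtained from a regular ring of mixed characteristic $(0,p)$ by extracting $p$-power roots of coordinates. We prove that a cover of degree $d$ that is étale outside $p$ becomes étale over $R_n$ up to $p^{4d/p^n}$. The bound is independent of the ring, of its dimension and of the cover, and is optimal up to an absolute factor. A version holds for arbitrary branch loci. As a second application of the method, we realize the Galois group of a complete discrete valuation field of mixed characteristic, with its Abbes–Saito filtration, as a quotient of one in characteristic $p$.

## 0. Introduction

### 0.1. Main results

Xiao [X2] studied the ramification filtration of Abbes and Saito [AS1] in mixed characteristic by deforming a uniformizer and a $p$-basis. His deformation is only approximately a ring homomorphism. In this paper we deform instead a two-dimensional ring that carries a lift of Frobenius. This shows how the filtration contracts along a Frobenius tower, and leads to a uniform form of Faltings's almost purity theorem.

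Let $R$ be a complete regular local ring of mixed characteristic $(0,p)$ whose residue field has a finite $p$-basis. Let $R_n$ be obtained by adjoining $p^n$-th roots of a regular system of parameters and of lifts of a $p$-basis. For $n\ge1$, the ring $R_n$ is regular and contains an element $\pi_n$ with $\pi_n^{p^n}R_n=pR_n$. This is the basic example of a *regular tower* (Definition 2.1.1).

For a finite extension $S/R$, we write $\mathfrak D(S/R)$ for the Dedekind different and $\mathfrak N(S/R)$ for the Noether different (Subsection 1.1). The first is computed in codimension one. The second controls the denominators of the separability idempotent, which are the subject of almost purity.

**Theorem A.** *Let $(R_n)$ be a regular tower and let $E$ be an extension of degree $d$ of $\operatorname{Frac}R_0$. Let $S_n$ be the integral closure of $R_n$ in $E\otimes_{R_0}R_n$. Let $n\geq1$, and let $g\in R_n$ be such that $S_n[1/pg]$ is étale over $R_n[1/pg]$.*

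1. *We have*
$$g\,\pi_n^{2d}\in\mathfrak D(S_n/R_n),\qquad g^2\pi_n^{4d}\in\mathfrak N(S_n/R_n).$$
*In particular, $g^2\pi_n^{4d}$ times the separability idempotent lies in the image of $S_n\otimes_{R_n}S_n$.*
2. *The element $g\pi_n^{2d}$ kills $\operatorname{Ext}^i_{R_n}(S_n,-)$ for $i>0$. It also kills the cokernel of $S_n\otimes_{R_n}R_{n'}\to S_{n'}$ for all $n'\ge n$.*
3. *For every $p$ and every $d=p^i>1$, there is an example with $g=1$ in which $\pi_n^c$ lies in neither different, for all $n\ge i$ and all $c\le d/2$.*

The passage from codimension one to the whole ring rests on the following statement, valid in every characteristic. The case $\mathfrak D=S$ is the Zariski–Nagata purity theorem.

**Theorem B.** *Let $R$ be a regular noetherian domain, and let $S$ be its integral closure in a finite étale algebra over $\operatorname{Frac}R$. Then*
$$\mathfrak D(S/R)^2\subseteq\mathfrak N(S/R)\subseteq\mathfrak D(S/R),$$
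*and $\mathfrak D(S/R)$ kills $\operatorname{Ext}^i_R(S,-)$ for $i>0$.*

For the last result, define a continuous increasing function by
$$\psi(a)=a\quad\Big(0\le a\le \tfrac p{p-1}\Big),\qquad \psi(j+c)=p^jc\quad\Big(j\in\mathbb Z_{\ge0},\ \tfrac1{p-1}\le c\le\tfrac p{p-1}\Big).$$

**Theorem C.** *Let $K$ be a complete discrete valuation field of mixed characteristic $(0,p)$ and absolute ramification index $e$, whose residue field has a finite $p$-basis. There are a complete discrete valuation field $F$ of characteristic $p$ and a continuous surjection $G_F\to G_K$ that maps $\mathrm{Fil}^{e\psi(b/e)}G_F$ onto $\mathrm{Fil}^bG_K$ for every rational $b>0$.*

Consequently, a single tensor functor to $p$-adic differential modules computes all the breaks of all $\mathbb Q_p$-representations of $G_K$ with finite monodromy (Corollary 3.4.5). The differential modules of [X2] are constructed one extension at a time.

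The decay of the different in a tower goes back to Tate [Ta]. In dimension one with perfect residue field, bounds like Theorem A follow from classical Herbrand functions. Almost purity is due to Faltings [F1, F2], and was generalized by Scholze [Sz], Kedlaya–Liu [KL] and Gabber–Ramero [GR]. These are statements at infinite level.

The closest result at finite level is Andreatta's refined almost étaleness [Ad]; see also [HIS]. For towers of toric type and $g=1$, it gives a denominator $p^{\ell/p^n}$ with $\ell$ depending on the cover. Theorem A shows that one may take $\ell=4d$, on every regular tower.

The second inclusion of Theorem B is in [AB], together with equality when $S$ is flat. We know no reference for the first. Concerning Theorem C, fields of norms [Wi, Sl] identify a *subgroup* of $G_K$ with a Galois group in characteristic $p$. The close fields theorem of Deligne and Hattori [Ha] treats the quotients $G_K/\mathrm{Fil}^bG_K$ with $b\le e$.

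We do not obtain a new proof of almost purity: Theorem B uses André's big Cohen–Macaulay algebras, whose construction depends on it. Theorem C concerns the non-logarithmic filtration only, and we do not address the integrality question for $p=2$ raised in [X2].

### 0.2. Idea of the proof

Normalize valuations and filtrations by $v(p)=1$, and put
$$\eta(a)=\min(pa,\ a+1).$$

**Step I: thickenings.** Write $\mathcal O_K=P/(\xi)$ with $P$ regular of dimension two, and lift $\mathcal O_L$ to a regular $P$-algebra $Q$. Two embeddings of $L$ are conjugate under the $a$-th ramification group exactly when they are joined by a connected family of homomorphisms out of $Q$ that is constant on $P$ modulo $p^a$. This is a version of Xiao's "$AS=TS$" theorem; compare also [AS2].

**Step II: Frobenius contracts.** Composition with a Frobenius lift turns a congruence modulo $p^a$ into one modulo $p^{\eta(a)}$. This is the estimate behind Frobenius descent for $p$-adic differential equations. By Step I, each level of the tower lowers a break $b$ to at most $\eta^{-1}(b)$.

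**Step III: the degree bounds the break.** In mixed characteristic, an extension of degree $p^s$ has break at most about $s$. After $n$ levels its break is therefore at most about $p^{s-n}$. This bounds the Dedekind different.

**Step IV: purity.** We split the cover over a faithfully flat algebra. Its primitive idempotents then lie in the inverse different, and Theorem B follows. The use of big Cohen–Macaulay algebras to test membership in an ideal goes back to Hochster and Huneke.

For Theorem C we take a Kummer tower in generic position. Adjoining generic variables to protect ramification is an idea of Borger [Bo], also used in [Ke, X2, Sa].

### 0.3. Why keep track of the level?

Arguments in $p$-adic Hodge theory often descend from a perfectoid ring to some $R_n$, where $n$ depends on an auxiliary cover. Over a finite extension of $\mathbb Q_p$, one makes $n$ uniform by using the finiteness of the set of extensions of given degree. This finiteness fails for infinite residue fields and in higher dimension. Theorem A replaces it: all covers of degree at most $d$ that are étale outside $p$ become étale up to $p^\varepsilon$ once $p^n\ge 4d/\varepsilon$.

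### 0.4. Structure of the paper

Section 1 recalls differents and ramification groups and proves three elementary estimates. Section 2 carries out Steps I and II. Section 3 proves Theorem B, then Theorem A, then Theorem C.

### 0.5. Notation

For a complete discrete valuation field $K$ of mixed characteristic $(0,p)$:

- $e_K$ is the absolute ramification index, and $v$ is the valuation with $v(p)=1$;
- $\mathbb C_K$ is the completion of an algebraic closure $\overline K$;
- $p^a$ denotes any element of $\mathbb C_K$ of valuation $a\in\mathbb Q_{>0}$;
- $G_K$ is the absolute Galois group, and $W_K$ is its wild inertia subgroup;
- $G_K^a=\mathrm{Fil}^{e_Ka}G_K$ is the non-logarithmic filtration of [AS1], renormalized.

Indices of filtrations are positive rational numbers. For a reduced affinoid $X$, we write $\mathcal O^+(X)$ for its ring of power-bounded functions, which is $p$-adically complete.

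## 1. Background Reviews

### 1.1. Differents

**Definition 1.1.1.** Let $R$ be a normal noetherian domain, let $E$ be a finite étale algebra over $\operatorname{Frac}R$, and let $S$ be the integral closure of $R$ in $E$. It is finite over $R$. The trace form identifies $\operatorname{Hom}_R(S,R)$ with
$$S^\vee=\{x\in E:\operatorname{Tr}(xS)\subseteq R\}.$$
Let $\mu:S\otimes_RS\to S$ be the multiplication. We set
$$\mathfrak D(S/R)=\{a\in S: aS^\vee\subseteq S\},\qquad \mathfrak N(S/R)=\mu\big(\operatorname{Ann}(\ker\mu)\big).$$

Both ideals commute with localization on $R$. Since $S$ is normal, membership in $\mathfrak D(S/R)$ can be tested at the primes of height one, and there after completion.

An element $\epsilon=\sum s_j\otimes t_j$ of $\operatorname{Ann}(\ker\mu)$ maps in $E\otimes_R E$ to $\mu(\epsilon)$ times the separability idempotent. Hence $\mu(\epsilon)x=\sum s_j\operatorname{Tr}(t_jx)$ for $x\in E$. This proves $\mathfrak N\subseteq\mathfrak D$.

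We use the existence of big Cohen–Macaulay algebras in the following form.

**Theorem 1.1.2** (André [An, §0.7]; Hochster–Huneke [HH] in equal characteristic). *If $R$ is a regular local ring and $R\subseteq T$ is a finite ring extension, then some $T$-algebra is faithfully flat over $R$.*

### 1.2. Ramification filtrations

In this subsection, $K$ is a complete discrete valuation field of mixed characteristic $(0,p)$.

**Notation 1.2.1.** For a finite extension $L/K$, let $\mathfrak d(L/K)$ be the valuation of its different. Given generators $z=(z_1,\dots,z_s)$ of $\mathcal O_L$ over $\mathcal O_K$, with ideal of relations $I$, the Abbes–Saito space is the affinoid over $\mathbb C_K$
$$X^a_{L/K}=\{u\in\mathcal O_{\mathbb C_K}^s:\ v(f(u))\ge a\text{ for all }f\in I\}.$$
A $K$-embedding $\sigma:L\to\mathbb C_K$ gives a point $\sigma(z)$ of this space.

**Proposition 1.2.2.** *The closed normal subgroups $G_K^a$ have the following properties.*

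1. *For any choice of $z$, two embeddings give points in the same connected component of $X^a_{L/K}$ if and only if they lie in the same $G_K^a$-orbit.*
2. *We have $G_K^a=\bigcap_{a'<a}G_K^{a'}$. For $a\le1/e_K$ this is the inertia group. The closure of $\bigcup_{a>1/e_K}G_K^a$ is $W_K$.*
3. *For any extension $K'/K$ of complete discrete valuation fields, $G^a_{K'}$ maps into $G^a_K$.*
4. *If the residue field is perfect and $a>1/e_K$, then $G_K^a$ is the classical upper ramification group of index $e_Ka-1$.*
5. *There is an extension $K'/K$ with perfect residue field and $e_{K'}=e_K$ such that $G_{K'}^a\to G_K^a$ is onto for all $a>1/e_K$. The same surjectivity holds for every $K'$ with $e_{K'}=e_K$ and separable residue extension.*

*Proof.* For (1)–(4), see [AS1, Theorems 3.3 and 3.8, Proposition 3.7]. Statement (5) is Saito's theorem on tangentially dominant extensions; see [Sa, Introduction and §1.1]. ∎

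**Lemma 1.2.3.** *Let $U\subseteq W_K$ be an open subgroup of index $p^s$. Then $G_K^a\subseteq U$ for $a>s+\frac1{p-1}+\frac1{e_K}$.*

*Proof.* By Proposition 1.2.2(5), we may assume that the residue field is perfect. For $u>0$, let $G_{K,u}$ be the classical upper ramification group of index $e_Ku$. It is unchanged by finite tame extensions of $K$. We must show that $G_{K,u}\subseteq U$ for $u>s+\frac1{p-1}$.

We use induction on $s$, the case $s=0$ being clear. Let $s\geq1$. Since $W_K$ is pro-$p$, the group $U$ lies in a normal subgroup of index $p$. After a finite tame extension of $K$, that subgroup is $W_{K_1}$ for a totally ramified cyclic extension $K_1/K$ of degree $p$.

In the present normalization, the break $t$ of $K_1/K$ is at most $\frac p{p-1}$, so $u>t$. Herbrand's formula gives $G_{K,u}=G_{K_1,\,u-(1-1/p)t}$. For both facts see [Se, Chapter IV]. As $(1-1/p)t\le1$, the induction hypothesis applies to $K_1$. ∎

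**Lemma 1.2.4.** *If $[L:K]=p$ and $G_K^a\subseteq G_L$, then $\mathfrak d(L/K)<(1-1/p)a$.*

*Proof.* The degree is prime, so $\mathcal O_L=\mathcal O_K[z]/(f)$ with $f$ monic. Let $z_1,\dots,z_p$ be the roots of $f$, and put $\rho=\max_{i>1}v(z_1-z_i)$. Then
$$\mathfrak d(L/K)=\sum_{i>1}v(z_1-z_i)\le(p-1)\rho.$$
On the disc $v(z-z_1)\ge\rho$ we have $v(f(z))\ge\rho+\mathfrak d(L/K)$. This disc contains two roots, so by Proposition 1.2.2(1) it is not contained in $X^a_{L/K}$. Therefore $a>\rho+\mathfrak d(L/K)\ge\frac p{p-1}\mathfrak d(L/K)$. ∎

**Notation 1.2.5.** The function $\eta$ is an increasing bijection of $\mathbb R_{\ge0}$ preserving the rationals. We write $\eta^n$ for its iterates, $n\in\mathbb Z$. Let $j(a)$ be the number of integers $s\ge1$ with $s+\frac1{p-1}<a$. Then
$$\psi(a)=\int_0^ap^{j(x)}dx,\qquad \psi(a)=p^n\eta^{-n}(a)\quad\text{for } n\ge j(a).$$

**Lemma 1.2.6.** *The connected component of $1$ in $\{w: v(w^{p^n}-1)\ge a\}$ is the disc $v(w-1)\ge\eta^{-n}(a)$. It meets $\mu_{p^n}$ in $\mu_{p^r}$, where $r=\max(n-j(a),0)$.*

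*Consequently, if $\mathcal O_L=\mathcal O_K[z_1,\dots,z_m]/(z_i^{p^n}-x_i)$ with units $x_i\in\mathcal O_K$, then every $G_K^a$-orbit of embeddings of $L$ has $p^{mr}$ elements.*

*Proof.* Distinct $p$-th roots of unity differ by an element of valuation $\frac1{p-1}$. Hence $v(w^p-1)=\eta(\max_{\zeta\in\mu_p}v(w-\zeta))$ for integral $w$. By induction, the locus in question is the union of the discs $v(w-\zeta)\ge\eta^{-n}(a)$ with $\zeta\in\mu_{p^n}$. Any two of these are equal or disjoint.

If $\zeta$ has order $p^s$ with $1\le s\le n$, then $\eta^n(v(\zeta-1))=n-s+1+\frac1{p-1}$. This is at least $a$ exactly when $s\le n-j(a)$. For the last assertion, $X^a_{L/K}$ is a product of $m$ such loci. ∎

## 2. Construction of Towers and Thickenings

### 2.1. Regular towers

**Definition 2.1.1.** Let $P$ be a noetherian domain of characteristic zero with an endomorphism $\varphi$ lifting the Frobenius of $P/p$. Write $\varphi(y)=y^p+p\delta(y)$. Let $\xi\in P$, and assume that

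- $P$ is $(p,\xi)$-adically complete;
- $P/p$ is regular and its Frobenius is finite;
- $\xi$ is a nonzerodivisor in $P/p$, and $\delta(\xi)$ is a unit.

Put $\xi_n=\varphi^n(\xi)$ and $R_n=P/(\xi_n)$. The rings $R_n$, with the maps $R_n\to R_{n+1}$ induced by $\varphi$, form a *regular tower*. For $n\ge1$, let $\pi_n$ be the image of $\xi$ in $R_n$.

The pair $(P,(\xi))$ is a prism [BS]. Towers generated by prisms are studied in [Is].

**Lemma 2.1.2.** *The $R_n$ are regular domains of characteristic zero, and the transition maps are finite and faithfully flat. For $n\ge1$ we have $\xi_n=\xi^{p^n}+pu_n$ with $u_n\in P^\times$. In particular, $\pi_n^{p^n}R_n=pR_n$.*

*Proof.* We have $u_1=\delta(\xi)$. Applying $\varphi$ to the formula for $\xi_n$ gives the formula for $\xi_{n+1}$, with $u_{n+1}\equiv\varphi(u_n)\bmod p$.

Every maximal ideal $\mathfrak m$ contains $p$ and $\xi$. Since $P/p$ is regular, $P_{\mathfrak m}$ is regular and $p\notin\mathfrak m^2$. For $n\ge1$ we have $\xi_n\equiv pu_n\bmod\mathfrak m^2$, so $R_n$ is regular.

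By Kunz's theorem, $\varphi$ is finite and faithfully flat modulo $p$. It is therefore finite and faithfully flat, and so are its base changes $R_n\to R_{n+1}$. Thus $R_0$ is regular too. Since $p,\xi_n$ is a regular sequence, $R_n$ has no $p$-torsion. Finally, $\operatorname{Spec}P/(p,\xi)$ is connected by completeness, hence so is $\operatorname{Spec}R_n$. ∎

**Example 2.1.3.** Let $R$ be as in Subsection 0.1, with parameters $t_i$. Let $C\subseteq R$ be a Cohen ring containing the chosen lifts $b_j$ of a $p$-basis. Then $R=C[[t_1,\dots,t_r]]/(p-f)$ with $f\in(t_1,\dots,t_r)$. Take
$$P=C[[t_1,\dots,t_r]],\qquad \varphi(b_j)=b_j^p,\qquad\varphi(t_i)=t_i^p,\qquad\xi=p-f.$$
Modulo the $t_i$ we have $\delta(\xi)\equiv\delta(p)$, which is a unit. We obtain $R_n=R[b_j^{1/p^n},t_i^{1/p^n}]$.

The toric tower over $\mathcal O_K\langle T_1^{\pm1},\dots,T_r^{\pm1}\rangle$ arises in the same way. Other Frobenius lifts give other towers, such as the cyclotomic one.

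Recall that a $p$-basis of a reduced $\mathbb F_p$-algebra is a family whose monomials with exponents less than $p$ form a basis over the subring of $p$-th powers.

**Lemma 2.1.4.** *Let $Q$ be a $p$-torsion-free ring with $Q/p$ reduced, and let $y_1,\dots,y_m\in Q$ lift a $p$-basis of $Q/p$. Let $A$ be a ring that is complete for an ideal $J$ containing a power of $p$. Given a homomorphism $Q\to A/J$, any choice of lifts to $A$ of the images of the $y_i$ extends uniquely to a lift $Q\to A$.*

*Proof.* The relative Frobenius of $\mathbb F_p[Y_1,\dots,Y_m]\to Q/p$ is an isomorphism, and the Frobenius of the polynomial ring is flat. So the cotangent complex of this map vanishes. By flatness over $\mathbb Z/p^N$, the same holds for $(\mathbb Z/p^N)[Y]\to Q/p^N$, which is therefore formally étale. Lift successively to the rings $A/J^k$. ∎

### 2.2. Thickenings

**Hypothesis 2.2.1.** For the rest of this section, $P$ is a complete local ring of dimension two.

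Then $R_n$ is the ring of integers of a complete discrete valuation field $K_n$, and $e_{K_n}=p^ne_{K_0}$. The residue extensions in the tower are purely inseparable. We embed all the $K_n$ in $\mathbb C=\mathbb C_{K_0}$ and write $\iota_n:P\to\mathcal O_{K_n}$ for the projection. Thus $\iota_{n+1}\circ\varphi=\iota_n$.

**Definition 2.2.2.** Let $L/K_n$ be finite. A *thickening* of $L/K_n$ consists of a finite homomorphism $\lambda:P\to Q$ and an $\mathcal O_{K_n}$-isomorphism $Q/\lambda(\xi_n)Q\cong\mathcal O_L$, where $Q$ is $p$-torsion-free and $Q/p$ is a complete discrete valuation ring.

The ring $Q/p$ then has a finite $p$-basis. We regard an embedding $L\to\mathbb C$ as a homomorphism $Q\to\mathcal O_{\mathbb C}$.

**Lemma 2.2.3.** *For $n\ge1$, every finite extension $L/K_n$ has a thickening $\lambda$. The map $\lambda\circ\varphi$ is then a thickening of $L/K_{n-1}$.*

*Proof.* Choose a surjection $P[u_1,\dots,u_s]\to\mathcal O_L$ extending $\iota_n$. Let $\widetilde P$ be the completion of the source at the inverse image of the maximal ideal. The rings $\widetilde P$, $\widetilde P/(\xi_n)$ and $\mathcal O_L$ are regular, of dimensions $s+2$, $s+1$ and $1$. Hence the kernel of $\widetilde P\to\mathcal O_L$ is generated by a part $\xi_n,f_1,\dots,f_s$ of a regular system of parameters.

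Put $Q=\widetilde P/(f_1,\dots,f_s)$. This ring is regular of dimension two, and $Q/\xi_nQ=\mathcal O_L$. It is finite over $P$ by completeness. We have $\xi_n\notin\mathfrak m_Q^2$ and $\xi_n\equiv pu_n\bmod\mathfrak m_Q^2$, so $p\notin\mathfrak m_Q^2$. Thus $Q$ is a thickening. The last assertion holds because $\varphi$ is finite and $\varphi(\xi_{n-1})=\xi_n$. ∎

**Definition 2.2.4.** Let $\lambda:P\to Q$ be a thickening of $L/K_n$, and let $\sigma,\sigma'$ be $K_n$-embeddings of $L$ in $\mathbb C$. A *path of level $a$* from $\sigma$ to $\sigma'$ is a connected reduced affinoid $X$ over $\mathbb C$ with a homomorphism $\tau:Q\to\mathcal O^+(X)$ such that

- $\tau\circ\lambda\equiv\iota_n\pmod{p^a\mathcal O^+(X)}$;
- $\tau$ specializes to $\sigma$ at some point of $X$, and to $\sigma'$ at some point of $X$.

**Proposition 2.2.5.** *There is a path of level $a$ from $\sigma$ to $\sigma'$ if and only if $\sigma$ and $\sigma'$ lie in the same $G_{K_n}^a$-orbit.*

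*Proof.* Choose generators $z=(z_1,\dots,z_s)$ of $Q$ over $P$. Their images give a presentation $\mathcal O_L=\mathcal O_{K_n}[u]/I$, and hence a space $X^a_{L/K_n}$.

Suppose that $(X,\tau)$ is a path. Let $f\in I$, and lift it to $\tilde f\in P[u]$. Then $(\lambda\tilde f)(z)\in\lambda(\xi_n)Q$. Since $\tau\lambda(\xi_n)\equiv\iota_n(\xi_n)=0$, we get
$$f(\tau(z))\equiv\tau\big((\lambda\tilde f)(z)\big)\equiv0\pmod{p^a}.$$
So $\tau(z)$ is a morphism $X\to X^a_{L/K_n}$ whose image contains $\sigma(z)$ and $\sigma'(z)$. Now apply Proposition 1.2.2(1).

Conversely, suppose that a connected component $X$ of $X^a_{L/K_n}$ contains $\sigma(z)$ and $\sigma'(z)$. The coordinates give a homomorphism
$$Q\to\mathcal O_{K_n}[u]/I\to\mathcal O^+(X)/p^a.$$
Let $y_1,\dots,y_m\in Q$ lift a $p$-basis of $Q/p$, and let $h_i\in\mathcal O_{K_n}[u]$ represent the image of $y_i$ in $\mathcal O_L$. By Lemma 2.1.4, the homomorphism lifts to $\tau:Q\to\mathcal O^+(X)$ with $\tau(y_i)=h_i(u)$. By construction, $\tau\lambda\equiv\iota_n\bmod p^a$.

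The specialization of $\tau$ at $\sigma(z)$ agrees with $\sigma$ modulo $p^a$, and agrees with it exactly on the $y_i$. By uniqueness, it equals $\sigma$. The same holds for $\sigma'$. ∎

### 2.3. Contraction by Frobenius

**Definition 2.3.1.** The tower is of *Kummer type* if there are units $x_1,\dots,x_m\in P$ lifting a $p$-basis of $P/p$ with $\varphi(x_i)=x_i^p$. In this case
$$\mathcal O_{K_n}=\mathcal O_{K_0}[z_1,\dots,z_m]/(z_i^{p^n}-\iota_0(x_i)).$$

**Proposition 2.3.2.** *For all $n\ge0$ and all $a$, we have $G_{K_n}^a\subseteq G_{K_0}^{\eta^n(a)}$. If the tower is of Kummer type, then $G^a_{K_n}=G_{K_n}\cap G_{K_0}^{\eta^n(a)}$.*

*Proof.* The tower that starts at any $K_r$ satisfies the same hypotheses, so it suffices to treat $n=1$. Let $L/K_0$ be a finite Galois extension containing $K_1$, and let $\sigma$ be its inclusion in $\mathbb C$. Let $\lambda$ be a thickening of $L/K_1$.

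Let $\gamma\in G_{K_1}^a$, and take a path $(X,\tau)$ of level $a$ from $\sigma$ to $\gamma\sigma$. For $y\in P$,
$$\tau\lambda\varphi(y)-\iota_0(y)=\big(\tau\lambda(y)^p-\iota_1(y)^p\big)+p\big(\tau\lambda(\delta y)-\iota_1(\delta y)\big).$$
The right side is divisible by $p^{\min(pa,\,a+1)}$. So $(X,\tau)$ is a path of level $\eta(a)$ for the thickening $\lambda\varphi$ of $L/K_0$. By Proposition 2.2.5, $\gamma\in G_{K_0}^{\eta(a)}G_L$. Since $L$ is arbitrary and $G_{K_0}^{\eta(a)}$ is closed, the inclusion follows.

Now assume that the tower is of Kummer type, and let $\gamma\in G_{K_1}\cap G_{K_0}^{\eta(a)}$. Take a path $(X,\tau)$ of level $\eta(a)$ from $\sigma$ to $\gamma\sigma$ for $\lambda\varphi$. The function $w_i=\tau\lambda(x_i)/\iota_1(x_i)$ satisfies $w_i^p\equiv1\bmod p^{\eta(a)}$, and it takes the value $1$ at a point. As $X$ is connected, Lemma 1.2.6 gives $w_i\equiv1\bmod p^a$.

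The displayed identity also shows that $(\tau\lambda(y)-\iota_1(y))^p$ is divisible by $p^{\min(1,\eta(a))}$ for all $y\in P$. Hence $\tau\lambda\equiv\iota_1\bmod p^c$, where $c=\min(1,\eta(a))/p>0$. Thus the two maps $P\to\mathcal O^+(X)/p^a$ agree modulo a nilpotent ideal and agree on the $x_i$. By Lemma 2.1.4, they are equal.

So $(X,\tau)$ is a path of level $a$ for $\lambda$. We conclude as before that $\gamma\in G_{K_1}^a$. ∎

## 3. Purity Theorems

### 3.1. Comparison of the two differents

*Proof of Theorem B.* The inclusion $\mathfrak N\subseteq\mathfrak D$ was recalled in Subsection 1.1. For the other assertions we may assume that $R$ is local.

Let $E$ be the given étale algebra and $d$ its degree. Let $T$ be the integral closure of $R$ in a finite Galois extension that splits $E$. By Theorem 1.1.2, there is a $T$-algebra $B$ that is faithfully flat over $R$. A subscript $B$ will denote $-\otimes_RB$. By flatness,
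$$S_B\subseteq (S^\vee)_B\subseteq E_B,$$
and the trace form identifies $(S^\vee)_B$ with $\operatorname{Hom}_R(S,B)$.

The $d$ homomorphisms $S\to T$ give homomorphisms $\sigma_1,\dots,\sigma_d:S\to B$. These induce an isomorphism $E_B\cong(B\otimes_R\operatorname{Frac}R)^d$. Let $\epsilon_1,\dots,\epsilon_d\in E_B$ be the corresponding idempotents. For $s\in S$ we have
$$s\epsilon_i=\sigma_i(s)\epsilon_i,\qquad\operatorname{Tr}(s\epsilon_i)=\sigma_i(s).$$
The second equality says that $\epsilon_i$ is the element of $(S^\vee)_B$ corresponding to $\sigma_i\in\operatorname{Hom}_R(S,B)$. Therefore $a\epsilon_i\in S_B$ for every $a\in\mathfrak D$.

For $a,b\in\mathfrak D$, consider
$$\epsilon=\sum_{i=1}^d(a\epsilon_i)\otimes(b\epsilon_i)\ \in\ S_B\otimes_BS_B.$$
The first equality shows that $(s\otimes1-1\otimes s)\epsilon=0$ for all $s\in S$. Moreover $\mu(\epsilon)=ab$. The annihilator of a finitely generated ideal commutes with flat base change, so $ab\in\mathfrak N S_B$. By faithful flatness, $ab\in\mathfrak N$.

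Finally, multiplication by $a\in\mathfrak D$ on $S_B$ factors through a free $B$-module:
$$S_B\xrightarrow{(\sigma_i)}B^d\xrightarrow{(c_i)\mapsto\sum c_i\,a\epsilon_i}S_B.$$
So, for $i>0$ and every $R$-module $N$, the element $a$ kills $\operatorname{Ext}^i_B(S_B,N_B)=\operatorname{Ext}^i_R(S,N)_B$. By faithful flatness, it kills $\operatorname{Ext}^i_R(S,N)$. ∎

### 3.2. Uniform almost purity

**Theorem 3.2.1.** *Assume Hypothesis 2.2.1. Let $L\subset\mathbb C$ be a finite extension of $K_0$, and put $p^i=[W_{K_0}:W_{K_0}\cap G_L]$. Then, for all $n\geq0$,*
$$\mathfrak d(LK_n/K_n)\le\frac{1+p+\dots+p^i}{p^n}<\frac{2[L:K_0]}{p^n}.$$

*Proof.* The second inequality holds because $p^i\le[L:K_0]$. For the first, choose a chain
$$W_{K_0}=U_0\supset U_1\supset\dots\supset U_i=W_{K_0}\cap G_L$$
in which each group is normal of index $p$ in the preceding one. It corresponds to a tower of cyclic extensions of the maximal tame extension of $K_0$.

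This tower descends to a finite tame extension $T_0/K_0$. We obtain fields $T_0\subset T_1\subset\dots\subset T_i=LT_0$, with cyclic steps of degree $p$ and with $U_s\subseteq G_{T_s}$. By transitivity of the different,
$$\mathfrak d(LK_n/K_n)\le\mathfrak d(T_0K_n/K_n)+\sum_{s=1}^i\mathfrak d(T_sK_n/T_{s-1}K_n).$$
The first term comes from a tame extension, so it is at most $1/e_{K_n}\le p^{-n}$.

Fix $s\ge1$ and put $M=T_{s-1}K_n$. The extension $T_sK_n/M$ has degree $1$ or $p$. Let $a>\eta^{s+1-n}(\frac1{p-1})$. Then
$$\eta^n(a)>\eta^{s+1}\Big(\frac1{p-1}\Big)=s+1+\frac1{p-1}.$$
Proposition 1.2.2(3), Proposition 2.3.2 and Lemma 1.2.3 give, in this order,
$$G_M^a\subseteq G_{K_n}^a\subseteq G_{K_0}^{\eta^n(a)}\subseteq U_s.$$
So $G_M^a$ fixes $T_sK_n$.

For every $k\in\mathbb Z$ we have $\eta^k(\frac1{p-1})\le\frac{p^k}{p-1}$. Indeed, equality holds for $k\le0$, and $\eta(x)\le px$ for all $x$. Lemma 1.2.4 now yields
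$$\mathfrak d(T_sK_n/M)\le\Big(1-\frac1p\Big)\frac{p^{s+1-n}}{p-1}=p^{s-n}.$$
Summing over $s$ proves the theorem. ∎

*Proof of Theorem A(1) and (2).* We check that $g\pi_n^{2d}\in\mathfrak D(S_n/R_n)$ at each prime $\mathfrak q$ of height one of $S_n$.

Suppose that $p\notin\mathfrak q$. If $g\notin\mathfrak q$, the extension is étale at $\mathfrak q$. If $g\in\mathfrak q$, we use that the residue characteristic is zero. The ramification is then tame, so the different divides a uniformizer of $R_n$ at $\mathfrak q\cap R_n$. Hence it divides $g$.

Suppose that $p\in\mathfrak q$. Then $\mathfrak q\cap R_n$ corresponds to a minimal prime $\mathfrak p$ of $(p,\xi)$ in $P$. Since $\varphi$ lifts Frobenius, $\mathfrak p$ is the unique prime lying over $\mathfrak p$ under $\varphi$. So $\varphi$ extends to the completion $\widehat P_{\mathfrak p}$, which defines a regular tower satisfying Hypothesis 2.2.1. Its terms $\mathcal O_{K_r}$ are the completed local rings of the $R_r$ at $\mathfrak p$.

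The completion of $E\otimes_{R_0}R_n$ at $\mathfrak q$ is a factor of $E\otimes_{R_0}K_n$. It therefore has the form $LK_n$ with $[L:K_0]\le d$. As $v(\pi_n)=p^{-n}$, Theorem 3.2.1 shows that its different divides $\pi_n^{2d}$.

This proves the assertion about $\mathfrak D$. The assertions about $\mathfrak N$ and $\operatorname{Ext}$ follow from Theorem B.

Finally, let $x\in S_{n'}$. Since $R_{n'}$ is normal, $\operatorname{Tr}(xS_n)\subseteq R_{n'}$. Since $R_{n'}$ is flat over $R_n$, this means that $x\in S_n^\vee\otimes_{R_n}R_{n'}$. Thus $g\pi_n^{2d}x\in S_n\otimes_{R_n}R_{n'}$. ∎

### 3.3. An example showing that the rate is optimal

*Proof of Theorem A(3).* Take $P=\mathbb Z_p[[t]]$ with $\varphi(1+t)=(1+t)^p$ and $\xi=t^2-p$. This tower is of Kummer type. Writing $\varpi=\sqrt p$, we have
$$K_0=\mathbb Q_p(\varpi),\qquad K_n=K_0\big((1+\varpi)^{1/p^n}\big).$$
Let $E=K_0(\varpi^{1/p^i})$, so that $d=p^i$, and let $n\ge i$. Write $G^a=G_{K_0}^a$.

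For a finite extension $M/K_0$, let $o_M(a)$ be the size of a $G^a$-orbit of embeddings of $M$. The residue field is perfect, so the classical formula for the different [CG, Lemma 2.1] reads
$$\mathfrak d(M/K_0)=\int_0^\infty\Big(1-\frac1{o_M(a)}\Big)da.$$

Put $\beta=i+\frac1{p-1}+\frac12$. For $a>\frac12$, the substitution $z=\varpi^{1/p^i}w$ identifies $X^a_{E/K_0}$ with the locus $v(w^{p^i}-1)\ge a-\frac12$. By Lemma 1.2.6, $o_E(\beta)=p$, and $G^{a}$ fixes $E$ for $a>\beta$.

The same lemma gives $o_{K_n}(a)=p^{n-j(a)}$ for $a\le\beta+\frac12$. In particular, $G^\beta$ and $G^{\beta+1/2}$ have the same orbits on the embeddings of $K_n$. Hence
$$G^\beta=(G^\beta\cap G_{K_n})\,G^{\beta+1/2}.$$
So the orbit of the inclusion of $E$ under $G^\beta\cap G_{K_n}$ has $p$ elements. It follows that $o_{EK_n}(a)\ge p\,o_{K_n}(a)$ for all $a\le\beta$. Therefore
$$\mathfrak d(EK_n/K_n)=\int_0^\infty\Big(\frac1{o_{K_n}(a)}-\frac1{o_{EK_n}(a)}\Big)da\ \ge\ \Big(1-\frac1p\Big)\frac{\psi(\beta)}{p^n}=\frac{p+1}{2p}\cdot\frac d{p^n}.$$
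This exceeds $v(\pi_n^c)$ when $c\le d/2$. Since $\mathfrak N\subseteq\mathfrak D$, the assertion follows. ∎

### 3.4. Generic Kummer towers and differential modules

In this subsection we prove Theorem C. Let $K$ be as in that theorem, with residue field $k$ and $e=e_K$.

**Construction 3.4.1.** Write $\mathcal O_K=C[[t]]/(\xi)$, where $C$ is a Cohen ring and $\xi$ is an Eisenstein polynomial. If $e=1$, take $\xi=t-p$. Let $x_1,\dots,x_{m-1}\in C$ lift a $p$-basis of $k$, and put $x_m=1+t$.

Let $C'$ be the $p$-adic completion of $C[y_1,\dots,y_m]_{(p)}$, and put $P=C'[[t]]$. The $2m$ units
$$(z_1,\dots,z_{2m})=(y_1,\dots,y_m,\ x_1+y_1,\dots,x_m+y_m)$$
lift a $p$-basis of $P/p=k(y)[[t]]$. By Lemma 2.1.4, there is a Frobenius lift $\varphi$ with $\varphi(z_i)=z_i^p$.

We check that $\delta(\xi)$ is a unit. The operator $\delta$ induces a Frobenius-semilinear map $\mathfrak m_P/\mathfrak m_P^2\to k(y)$. It sends $p$ to $1$, and $t$ to the reduction of $((1+y_m)^p-1-y_m^p)/p$, which is not $1$. If $e\ge2$, then $\xi$ is a unit times $p$ modulo $\mathfrak m_P^2$. If $e=1$, then $\xi=t-p$. In both cases the image of $\xi$ is nonzero.

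We obtain a tower $(K_n)$ of Kummer type, in which $K_0$ is the completion of $K(y)$ for the Gauss norm. Put
$$K_\infty=\bigcup_nK_n,\qquad H=G_{K_\infty},\qquad F=k(y)((t)).$$

We have $[K_{n+1}:K_n]=p^{2m}$ and $\Omega_{\mathcal O_{K_{n+1}}/\mathcal O_{K_n}}\cong(\mathcal O_{K_{n+1}}/p)^{2m}$. So the tower is strictly deeply ramified in the sense of Scholl [Sl]. Since $\mathcal O_{K_n}/p=\mathcal O_F/(t^{ep^n})$, its field of norms is $F$.

Scholl's theorem gives an isomorphism $G_F\cong H$. It is compatible with ramification in the following sense, by Hattori [Ha, Theorem 1.3] and Ohkubo [Oh]. Let $L$ be a finite Galois extension of some $K_{n_0}$, and let $F_L/F$ correspond to $LK_\infty/K_\infty$. Then
$$b(F_L/F)=\lim_{n\to\infty}b(LK_n/K_n),\tag{3.4.2}$$
where $b(M'/M)=\inf\{b:\mathrm{Fil}^bG_M\subseteq G_{M'}\}$.

**Proposition 3.4.3.** *For all $a$, we have $\mathrm{Fil}^{e\psi(a)}G_F=H\cap G_{K_0}^a$.*

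*Proof.* Every open normal subgroup of $H$ has the form $U=H\cap G_L$, with $L$ as above. Put
$$\beta_n=\inf\{a:G_{K_n}\cap G^a_{K_0}\subseteq G_L\},\qquad\beta=\inf\{a:H\cap G_{K_0}^a\subseteq U\}.$$
By compactness, $\beta_n$ decreases to $\beta$. By Proposition 2.3.2, $b(LK_n/K_n)=ep^n\eta^{-n}(\beta_n)$. This equals $e\psi(\beta_n)$ for large $n$. So (3.4.2) gives $b(F_L/F)=e\psi(\beta)$.

Both filtrations in the statement are left continuous. By compactness again, each of the two groups lies in $U$ exactly when $a>\beta$. They are closed normal subgroups of $H$ contained in the same open normal subgroups, so they are equal. ∎

The next proposition is where the variables $y_i$ are needed.

**Proposition 3.4.4.** *For $a>1/e$, the map $H\cap G_{K_0}^a\to G_K^a$ is onto.*

*Proof.* Let $M\subset\overline{K_0}$ be the fixed field of $G_{K_0}^a$. It contains the maximal tame extension of $K_0$, and hence $\mu_p$. We write $z_i$ also for its image in $K_0$, and take its $p$-power roots in the tower.

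Put $j=j(a)$ and $w_i=z_i^{1/p^j}$. By Lemma 1.2.6, we have $w_i\in M$, and the field
$$N_r=MK_{j+r}=M\big(w_1^{1/p^r},\dots,w_{2m}^{1/p^r}\big)$$
has degree $p^{2mr}$ over $M$.

**Step 1.** *If $0\ne\alpha\in\{0,\dots,p-1\}^{2m}$, then $w^\alpha$ is not of the form $c\nu^p$ with $c\in\overline K$ and $\nu\in M$.*

Suppose that it is. Let $K''$ be the completion of $K(y,y')$ for the Gauss norm, where $y'$ is a second set of $m$ variables. The fields $K_0$ and $\overline K$ are linearly disjoint over $K$. So the two continuous embeddings $K_0\to K''$ given by $y\mapsto y$ and $y\mapsto y'$ extend to $\overline K$-embeddings $\rho,\rho':\overline{K_0}\to\overline{K''}$.

By Proposition 1.2.2(3), the group $G_{K''}^a$ fixes $\rho(M)$ and $\rho'(M)$. Hence
$$h=\frac{\rho(z^\alpha)}{\rho'(z^\alpha)}=\Big(\frac{\rho(\nu)}{\rho'(\nu)}\Big)^{p^{j+1}}$$
has a $p^{j+1}$-th root fixed by $G_{K''}^a$.

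On the other hand, the reductions of the $\rho(z_i)$ and $\rho'(z_i)$ are $4m$ pairwise non-associated irreducible polynomials in $k[y,y']$. So $h$ is a unit whose reduction is not a $p$-th power, and $\mathcal O_{K''}[Z]/(Z^{p^{j+1}}-h)$ is a discrete valuation ring. By Lemma 1.2.6, every $p^{j+1}$-th root of $h$ has a $G_{K''}^a$-orbit with $p$ elements. This is a contradiction.

**Step 2.** *If $c\in M\cap\overline K$ is a $p$-th power in some $N_r$, then it is a $p$-th power in $M$.*

Suppose not, and take a counterexample $(c,r)$ with $r$ minimal. Kummer theory for $N_r/N_{r-1}$ gives
$$c=\prod_iw_i^{\alpha_i/p^{r-1}}\cdot\nu^p,\qquad\nu\in N_{r-1},\quad0\ne\alpha\in\{0,\dots,p-1\}^{2m}.$$
By Step 1, $r\ge2$.

Choose $i$ with $\alpha_i\ne0$, and put $\omega=w_i^{1/p^{r-2}}$. Let $N'$ be generated over $M$ by $\omega$ and by the $w_l^{1/p^{r-1}}$ with $l\ne i$. Comparing degrees, $N_{r-1}=N'(\omega^{1/p})$ has degree $p$ over $N'$. So $\omega$ is not a $p$-th power in $N'$.

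Taking the norm of the displayed equation to $N'$ shows that $(-1)^{p-1}\omega$ is a $p$-th power in $N'$. For odd $p$ this is a contradiction. For $p=2$, it shows that $\sqrt{-1}$ lies in $N_{r-1}$ but not in $N'$. Then $(-1,r-1)$ is a counterexample, contrary to the minimality of $r$.

**Step 3.** Suppose that the map in the statement is not onto. Since $G_K^a$ is pro-$p$, some nontrivial character $G_K^a\to\mu_p$ kills its image. This is the Kummer character of an element $c\in\overline K$ fixed by $G_K^a$, and so $c\in M$.

By Proposition 1.2.2(5), the map $G_{K_0}^a\to G_K^a$ is onto. Hence $c$ is not a $p$-th power in $M$. But $c^{1/p}$ is fixed by $H\cap G_{K_0}^a$, so it lies in $MK_\infty=\bigcup_r N_r$. This contradicts Step 2. ∎

*Proof of Theorem C.* Take the composite $G_F\cong H\subset G_{K_0}\to G_K$. For $b>1$, the assertion follows from Propositions 3.4.3 and 3.4.4 with $a=b/e$. By Proposition 1.2.2(2), it follows that $H\cap W_{K_0}$ maps onto $W_K$.

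The extensions $K_n/K_0$ have $p$-power ramification index and purely inseparable residue extension. They thus have no nontrivial tame subextension, so $HW_{K_0}=G_{K_0}$. Since $K_0/K$ is a Gauss extension, $G_{K_0}$ maps onto $G_K$, and its inertia group maps onto that of $K$.

Therefore $H$ maps onto $G_K$, and its intersection with the inertia group of $K_0$ maps onto the inertia group of $K$. By Proposition 3.4.3, this is the assertion for $b\le1$. ∎

Kedlaya [Ke] attaches an overconvergent $(\varphi,\nabla)$-module to each $\mathbb Q_p$-representation of $G_F$ on which inertia acts through a finite quotient. His construction is a fully faithful exact tensor functor. Xiao [X1] proved that the non-logarithmic breaks defined by the radii of convergence of this module are the Abbes–Saito breaks of the representation. Composing with restriction along the surjection $G_F\to G_K$ gives the following.

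**Corollary 3.4.5.** *There is a fully faithful exact tensor functor $D$ from the $\mathbb Q_p$-representations of $G_K$ with finite monodromy to the overconvergent $(\varphi,\nabla)$-modules associated with $F$. If $V$ has Abbes–Saito breaks $b_1,\dots,b_r$, counted with multiplicity, then the non-logarithmic differential breaks of $D(V)$ are $e\psi(b_1/e),\dots,e\psi(b_r/e)$.*
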